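\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Soliton resolution for the Lieb--Liniger gas]{Soliton Resolution for the Attractive Lieb--Liniger Gas, Uniformly in the Number of Particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
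\begin{abstract}
We study $N$ bosons on the line with an attractive $\delta$-interaction of mean-field strength, starting from a generic product state of finite energy and variance. The known mean-field estimates for this system stop at times of order $\log N$. We prove that along every sequence of times $t_N\to\infty$, however fast it grows, all short-range correlations of the gas are those of a random multisoliton of the focusing cubic nonlinear Schr\"odinger equation (NLS). The masses and velocities of the solitons are given by the Zakharov--Shabat eigenvalues of the initial state. For $t_N=o(N)$ we identify the multisoliton: it is an exact NLS solution whose eigenvalues have Gaussian fluctuations of size $N^{-1/2}$. It follows that the mean-field description of the solitons is valid precisely for $t=o(\sqrt N)$, and that breathers dissociate after that time. The proof combines the many-body virial identity with the Darboux transformation and a de Finetti theorem that is insensitive to the spreading of the gas.
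\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
In the mean-field scaling, the attractive Lieb--Liniger (LL) Hamiltonian is
\begin{equation}\label{eq:H}
H_N=-\sum_{i=1}^N\partial_i^2-\frac2N\sum_{1\le i<j\le N}\delta(x_i-x_j).
\end{equation}
It acts on $L^2_{sym}(\R^N)$ and has form domain $H^1$. A dilation reduces any other attractive coupling of order $1/N$ to this one. Let $\Phi_N(t)=e^{-itH_N}\phi_0^{\otimes N}$ with $\|\phi_0\|_2=1$, let $\gamma_N^{(k)}(t)$ be its $k$-particle reduced density matrix, and write $P_u=|u\rangle\langle u|$. The mean-field limit is the statement that, for fixed $t$,
\begin{equation}\label{eq:chaos}
\lim_{N\to\infty}\Tr\big|\gamma_N^{(k)}(t)-P_{\phi(t)}^{\otimes k}\big|=0,
\end{equation}
where $\phi$ solves the focusing cubic NLS
\begin{equation}\label{eq:NLS}
i\partial_t\phi+\partial_x^2\phi+2|\phi|^2\phi=0,\qquad \phi(0)=\phi_0 .
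\end{equation}

Both systems simplify as $t\to\infty$. At fixed $N$, the particles separate into freely moving bound clusters. A generic solution of \eqref{eq:NLS} separates into solitons and decaying radiation. Since \eqref{eq:chaos} is not uniform in time, it does not relate these two pictures. This article describes the gas when $N$ and $t$ are both large, with no relation imposed between them.

\subsection{Prior results}
After work of Adami, Bardos, Golse, and Teta \cite{ABGT}, the limit \eqref{eq:chaos} for the LL model was proved by Ammari and Breteaux \cite{AB}. Rosenzweig \cite{Ros} obtained a rate for both signs of the coupling. For $\phi_0\in H^2$ his bound is of order $e^{Ct}N^{-1/6}$, which is small for $t$ up to a multiple of $\log N$. Longer times have been reached for other models, either when the condensate disperses in $\R^3$ \cite{DL,NRS} or when it is stationary and homogeneous \cite{BBM}. Neither mechanism applies to moving solitons accompanied by large radiation.

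The bound states of \eqref{eq:H} were found by McGuire \cite{McG}, and the completeness of the Bethe eigenfunctions is proved in \cite{HO}. These results concern fixed $N$. On the classical side, soliton resolution for \eqref{eq:NLS} goes back to Zakharov and Shabat \cite{ZS}. For the data considered here it was proved by Borghese, Jenkins, and McLaughlin \cite{BJM} by Riemann--Hilbert methods.

In the physics literature, Lai and Haus \cite{LH} described the quantum spreading of solitons. Yurovsky, Malomed, Hulet, and Olshanii \cite{YMHO} predicted that many-body effects dissociate breathers, and Marchukov et al.\ \cite{Mar} computed the responsible fluctuations in a linearized theory. We are not aware of an earlier proof of these predictions, or of a soliton resolution that is uniform in $N$.

\subsection{Overview of main results}
To $u\in L^2(\R)$ one associates the Wronskian $a(\la;u)$ of the Jost solutions of the Zakharov--Shabat system. It is holomorphic in the upper half-plane $\C_+$. Its zeros are called eigenvalues, and each has a norming constant $b\ne0$ (see Section~\ref{ssec:nls}). We write $\U(z,b)$ for the multisoliton with eigenvalues $z=(z_j)$ and norming constants $b=(b_j)$. The function $t\mapsto\U(z,be^{-iz^2t})$, with products taken componentwise, solves \eqref{eq:NLS}. An eigenvalue $v+i\eta$ describes a soliton of mass $2\eta$ and velocity $2v$, located near $\eta^{-1}\log|b|$.

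Throughout the article we assume that
\begin{equation}\label{eq:ass}
\begin{gathered}
\phi_0\in H^1(\R),\qquad x\phi_0\in L^2(\R),\qquad\|\phi_0\|_2=1,\\
a_0:=a(\cdot\,;\phi_0)\text{ has no zeros on $\R$ and only simple zeros in $\C_+$}.
\end{gathered}
\end{equation}
The second line holds for an open dense set of data \cite{BC}. There are then finitely many eigenvalues $z_j=v_j+i\eta_j$, $1\le j\le J$, with norming constants $b_j$. The radiation may be large, and the velocities $v_j$ need not be distinct.

Let $\chi_R$ be multiplication by the indicator of $\{x\in\R^k:\max_{i,j}|x_i-x_j|\le R\}$. It selects groups of particles that are close to one another, anywhere on the line.

\begin{thm}[Soliton resolution at all times]\label{thm:res}
Let $t_N\to\infty$ be arbitrary. There are random vectors $b_N\in(\C\setminus\{0\})^J$, with $\log|b_{N,j}|/(2\eta_jt_N)\to v_j$ in probability, such that $U_N=\U(z,b_N)$ satisfies
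\begin{equation}\label{eq:main}
\lim_{N\to\infty}\Tr\Big|\chi_R\Big(\gamma_N^{(k)}(t_N)-\E\,P_{U_N}^{\otimes k}\Big)\chi_R\Big|=0
\qquad\text{for all }k\ge2,\ R>0 .
\end{equation}
\end{thm}

Thus a fraction $2\eta_j$ of the particles is bound in the $j$-th soliton at all large times, and the other particles are dispersed. If $J=0$, then $U_N=0$ and the whole gas disperses.

The second theorem determines the positions and relative phases of the solitons. Set
\begin{equation}\label{eq:bplus}
d\nu_0(p)=-\frac1\pi\log|a_0(p)|\,dp,\qquad
b_j^+=b_j\exp\Big(\int\frac{i\,\sgn(v_j-p)}{z_j-p}\,d\nu_0(p)\Big).
\end{equation}
Let $z(u)$ be the vector of eigenvalues of $u$ near $\phi_0$. Let $\Xi$ be the centered Gaussian vector in $\C^J$ such that, for every real linear form $l$ on $\C^J$,
\begin{equation}\label{eq:cov}
\operatorname{Var}l(\Xi)=\big\|(1-P_{\phi_0})\nabla_{\bar u}(l\circ z)(\phi_0)\big\|_2^2 .
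\end{equation}

\begin{thm}[Law of the solitons]\label{thm:law}
Let $t_N\to\infty$ and $t_N=o(N)$. Then \eqref{eq:main} holds with
\[
U_N=\U\big(\zeta_N,\,b^+e^{-i\zeta_N^2t_N}\big),
\]
where the $\zeta_N\in\C_+^J$ are random and $\sqrt N(\zeta_N-z)\to\Xi$ in law. The Gaussian vector $\Re\Xi\in\R^J$ is nondegenerate. If $\phi_0$ is a multisoliton, then \eqref{eq:main} holds for all $k\ge1$ without the factors $\chi_R$.
\end{thm}

\begin{cor}[Time of validity of mean-field theory]\label{cor}
Let $J\ge1$, $\phi_0\in H^2(\R)$, and $T_N\ge0$. Then
\[
\lim_{N\to\infty}\sup_{0\le t\le T_N}\Tr\big|\chi_R\big(\gamma_N^{(k)}(t)-P_{\phi(t)}^{\otimes k}\big)\chi_R\big|=0\quad\text{for all }k\ge2,\ R>0
\]
if and only if $T_N=o(\sqrt N)$. If $\phi_0$ is a multisoliton, then \eqref{eq:chaos} itself holds uniformly on $[0,T_N]$ if and only if $T_N=o(\sqrt N)$.
\end{cor}

\begin{remark}
Classical solitons with equal velocities stay together forever and form a breather. In Theorem~\ref{thm:law} the $j$-th soliton is at $2t_N\Re\zeta_{N,j}+O(1)$. Since $\Re\Xi$ is nondegenerate, the constituents of a breather are at distances of order $t_N/\sqrt N$ when $\sqrt N\ll t_N\ll N$. This proves the dissociation predicted in \cite{YMHO}.
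\end{remark}

\begin{remark}
The proofs use compactness and give no rates. They also say nothing about the phase coherence of the dispersed particles, which $\chi_R$ does not see.
\end{remark}

\subsection{Road map of the proof}
Let $D=-i\partial_x$, and let $\mathcal E=\frac23\sum_j\eta_j^3$ be the binding energy of the solitons. The central quantity is
\begin{equation}\label{eq:GN}
G_N(t)=\Tr\Big[\Big(D-\frac x{2t}\Big)^2\gamma_N^{(1)}(t)\Big]-V_N(t)+\mathcal E,\qquad
V_N=\frac{N-1}N\langle\Phi_N,\delta(x_1-x_2)\Phi_N\rangle .
\end{equation}
It is the pseudoconformal energy of Ginibre and Velo \cite{GV}, shifted by $\mathcal E$. We show that $G_N(t_N)\to0$ and that this forces \eqref{eq:main}.

First, we replace $\Phi_N(t)$ by a random classical field. The quantitative de Finetti theorem needs the number of occupied modes to be $o(N)$, whereas the gas fills an interval of length $t$. We overcome this by observing the positions of a few particles: by exchangeability, they locate every region of high density. The quantized Wronskian is exactly conserved, so the random field has nearly the same eigenvalues as $\phi_0$.

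Second, the virial identity gives $(t^2G_N)'=t(2\mathcal E-V_N)$. An identity for the Darboux transformation shows that the classical potential energy is at least $2\mathcal E$ on time average. We encode this fact in a polynomial corrector, which can be differentiated along the $N$-body flow. No Gronwall estimate over long times is needed.

Finally, for Theorem~\ref{thm:law} we condition on the quantized eigenvalues. We then follow the norming constants with the quantum Lax equation, making an error $o(1/t_N)$ per unit time.

\subsection{Organization of the paper}
Section~\ref{sec:pre} collects preliminaries. Section~\ref{sec:field} constructs the classical field, and Section~\ref{sec:cl} contains the classical estimates. In Section~\ref{sec:G} we estimate $G_N$. The main results are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:pre}
The following notation is used throughout.
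\begin{center}\small
\begin{tabular}{|l|l|}\hline
$V(u)$, $K_t(u)$ & $\|u\|_4^4$ and $\|(D-x/2t)u\|_2^2$\\
$G_t(u)$ & $K_t(u)-V(u)+\mathcal E$\\
$S_t$, $X(u)$ & the flow of \eqref{eq:NLS} and its vector field $iu''+2i|u|^2u$\\
$\dot F(u)$ & $dF(u)X(u)$, the derivative of $F$ along the flow\\
$\varphi$ & a function in $C_c^\infty(\R;[0,1])$ equal to $1$ near $0$\\
$o_P(1)$ & a random variable tending to $0$ in probability\\\hline
\end{tabular}
\end{center}

\subsection{The 1D cubic NLS}\label{ssec:nls}
For $u\in L^2$ and $\la\in\C_+$, the Jost solutions $\psi^\mp=e^{\mp i\la x/2}m^\mp$ are defined by
\begin{equation}\label{eq:ZS}
\psi'=\begin{pmatrix}-i\la/2&-\bar u\\u&i\la/2\end{pmatrix}\psi,\qquad m^-(-\infty)=\binom10,\quad m^+(+\infty)=\binom01 .
\end{equation}
Their Wronskian is $a=\det(m^-,m^+)$. At a zero $z$ of $a$, the norming constant is defined by $\psi^-=b\psi^+$, that is, $m^-(x)=be^{izx}m^+(x)$.

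Let $g=i(\la-D)^{-1}$. Its kernel is $e^{i\la(x-y)}1_{y<x}$, and $\Re g\ge0$, $\|g\|\le1/\Im\la$. Iterating \eqref{eq:ZS} gives
\begin{equation}\label{eq:rods}
a(\la;u)=\sum_{r\ge0}\frac{(-1)^r}{r!}\int 1_{\{\text{the intervals }[y_i,x_i]\text{ are disjoint}\}}\prod_{i=1}^r\bar u(x_i)g(x_i,y_i)u(y_i)\,dx\,dy .
\end{equation}
Moreover $m_1^-(x)=a(\la;1_{(-\infty,x)}u)$ and $m_2^-=g(um_1^-)$, with symmetric formulas for $m^+$. We use the following known facts; see \cite{FT} for Schwartz potentials and \cite{KT18,KT24} for Sobolev potentials.

\begin{prop}\label{prop:known}
\begin{enumerate}
\item[(i)] For $u\in L^2$ we have $|m^\pm|\le1$. There is a measure $\nu_u\ge0$ on $\R$ such that
\[
a(\la;u)=\prod_z\frac{\la-z}{\la-\bar z}\,\exp\Big(-\int\frac{i\,d\nu_u(p)}{\la-p}\Big),\qquad \|u\|_2^2=\sum_z2\eta+\nu_u(\R),
\]
where $z=v+i\eta$ runs over the zeros. If $u\in H^1$ and $\xi\in\R$, then
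\begin{equation}\label{eq:trace}
\|(D-\xi)u\|_2^2-V(u)=\sum_z\Big(2\eta(v-\xi)^2-\frac23\eta^3\Big)+\int(p-\xi)^2d\nu_u(p).
\end{equation}
\item[(ii)] The potentials with $\nu_u=0$ and finitely many zeros, all simple, are the multisolitons $\U(z,b)$. They are Schwartz functions, uniquely determined by $(z,b)$, and every $b$ with nonzero entries occurs.
\item[(iii)] Along Schwartz solutions of \eqref{eq:NLS}, $a$ is constant and $\partial_t\psi^\mp=(\mathsf V\mp i\la^2/2)\psi^\mp$, where
\[
\mathsf V=\begin{pmatrix}i\la^2/2-i|u|^2&i\bar u'+\la\bar u\\iu'-\la u&-i\la^2/2+i|u|^2\end{pmatrix}.
\]
\item[(iv)] Let $u$ be a Schwartz solution with eigenvalue $z=v+i\eta$ and eigenfunction $\psi$. Its Darboux transform $\tilde u=u-2\eta\bar\psi_1\psi_2/|\psi|^2$ is a Schwartz solution, and $a(\la;\tilde u)=a(\la;u)(\la-\bar z)/(\la-z)$. At fixed time this transformation is defined for $u\in L^2$. Its inverse adds a new eigenvalue and depends smoothly on that eigenvalue.
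\end{enumerate}
\end{prop}

\subsection{Wick operators}
A \emph{symbol} is a series $F(u)=\sum_{r,s}\langle u^{\otimes r},F_{r,s}u^{\otimes s}\rangle$, with $r-s$ fixed, such that $\|F\|_*=\sum10^{r+s}\|F_{r,s}\|<\infty$. Its Wick quantization $\wh F$ is obtained by replacing $\bar u$ and $u$ with $N^{-1/2}$ times the creation and annihilation operators, in normal order. Between sectors with at most $2N$ particles, Wick's theorem (see \cite[Section 2]{AN}) gives
\begin{equation}\label{eq:wick}
\|\wh F\|\le\|F\|_*,\qquad\|\wh F\,\wh G-\wh{FG}\|\le CN^{-1}\|F\|_*\|G\|_* .
\end{equation}
In particular, Wick operators commute up to $O(1/N)$. Suppose that $F$ is gauge invariant, meaning $r=s$. Its expectation in a state of $N-o(N)$ particles is then $\sum_r\Tr F_{r,r}\gamma^{(r)}+o(1)$. Its expectation in $\phi_0^{\otimes N}$ is $F(\phi_0)+O(1/N)$.

The $r$-th operator in \eqref{eq:rods} has norm at most $(\Im\la)^{-r}/r!$. Hence $a(\la)$ and the components of $m^\pm(x,\la)$ are symbols. They are holomorphic in $\la$ and bounded uniformly in $x$. The entries of the transfer matrix $T(x,y)$ of \eqref{eq:ZS} are also symbols. Hilbert--Schmidt bounds give $\|T(x,y)-1\|_*\le C|x-y|^{1/2}$ for $|x-y|\le1$.

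\subsection{The virial identity}
Let $\delta_\ep$ be a standard mollifier. As in \cite{Ros}, H\"older continuity in one variable gives
\begin{equation}\label{eq:moll}
|\langle F,(\delta-\delta_\ep)(x_1-x_2)\,G\rangle|\le C\ep^{1/2}\|\langle D_1\rangle F\|\,\|\langle D_1\rangle G\| .
\end{equation}
Write $\langle B\rangle=\Tr B\gamma_N^{(1)}(t)$. We have $V_N\le C\langle D^2\rangle^{1/2}$, and the energy $\langle D^2\rangle-V_N$ is conserved. Furthermore,
\[
\frac d{dt}\langle x^2\rangle=2\langle xD+Dx\rangle,\qquad\frac d{dt}\langle xD+Dx\rangle=4\langle D^2\rangle-2V_N .
\]
These follow from the usual identities for the potential $\delta_\ep$, since $\delta_\ep$ and $-x\delta_\ep'$ both converge to $\delta$ as bounded forms on $H^1$. Consequently, uniformly in $N$,
\begin{equation}\label{eq:virial}
\langle D^2\rangle\le C,\qquad\langle x^2\rangle\le C(1+t^2),\qquad\frac d{dt}\big(t^2G_N\big)=t(2\mathcal E-V_N).
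\end{equation}

\section{From the wave function to a classical field}\label{sec:field}
\subsection{The quantum Lax equation}
Quantized Jost solutions are the basis of the quantum inverse scattering method \cite{Skl,Gut}. We verify their equation of motion in the form we need.

\begin{lemma}[Exact Heisenberg equation]\label{lem:lax}
Let $F$ be $a(\la)$, or a component of $\int f\psi^\pm dx$ with $f\in C_c^\infty$. Then $\dot F$ is a symbol and $i[H,\wh F]=\wh{\dot F}$. Here $H$ is the extension of \eqref{eq:H} to Fock space, with the same coupling.
\end{lemma}
\begin{proof}
The derivative $\dot F$ is given by Proposition~\ref{prop:known}(iii). Integrate the terms containing $u'$ or $\bar u'$ by parts and use \eqref{eq:ZS}. What remains are integrals of test functions against components of $m^\pm$, $um^\pm$, $\bar um^\pm$, and $|u|^2m^\pm$. These are symbols.

On each sector, $\wh F$ is a finite sum of integral operators. Their kernels are supported where the arguments of $u$ and $\bar u$ alternate. Differentiating a kernel in one argument gives a kernel of the same type, plus delta functions identifying that argument with a neighbor of the opposite type. The resulting operators are bounded, by Schur's test and Cauchy--Schwarz. Thus $\wh F$ and $\wh F^*$ are bounded on $H^1$.

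It therefore suffices to check the identity as a form on tensor powers of Schwartz functions. There Wick's theorem applies, and the single contractions give $\wh{\dot F}$. A double contraction with the interaction places two arguments of the same type at one point. It vanishes, because the argument between them is then integrated over an interval of length zero.
\end{proof}

In particular $\wh a(\la)$ is conserved, and \eqref{eq:wick} gives
\begin{equation}\label{eq:conc}
\|(\wh a(\la)-a_0(\la))\Phi_N(t)\|\le C_\la N^{-1/2}\qquad\text{for all }t .
\end{equation}
The same holds for the derivative in $\la$.

The operators $\wh a(\la)$, $\la\in\C_+$, and their adjoints also commute exactly. For a repulsive coupling they are diagonal in the Bethe eigenfunction expansion \cite{Skl,Gut}. On each sector they are polynomials in the coupling, so the commutation relations hold for either sign.

\subsection{Dilute regions}
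Let $\Omega$ be a finite union of intervals, and put
\[
h_\Omega(u)=\langle1_{\Omega^c}u,g1_{\Omega^c}u\rangle,\qquad\mathcal R_\Omega(u)=a(\la;u)-a(\la;1_\Omega u)e^{-h_\Omega(u)} .
\]
For a symmetric unit vector $\Psi$, with probabilities taken under $|\Psi|^2$, set
\[
\pi_\ell=\mathbb P\big(\dist(x_1,\partial\Omega)\le\ell\big)+\mathbb P\big(x_1\notin\Omega,\ |x_1-x_2|\le\ell\big).
\]

\begin{lemma}[Dilute regions contribute linearly]\label{lem:dilute}
If $\Psi$ has at most $N$ particles, then
\[
\|\wh{\mathcal R_\Omega}\Psi\|\le C_\la\big(e^{-\ell\Im\la}+\pi_\ell^{1/2}\big).
\]
For $u$ in a bounded subset of $L^2$, the same bound holds for $|\mathcal R_\Omega(u)|$. In that case the two terms of $\pi_\ell$ are computed with the measures $|u|^2$ and $|u|^2\otimes|u|^2$.
\end{lemma}
\begin{proof}
The symbol $a(\la;1_\Omega u)e^{-h_\Omega(u)}$ has the expansion \eqref{eq:rods} with a different indicator. This indicator requires that each interval $[y_i,x_i]$ has both endpoints in $\Omega$ or both in $\Omega^c$, and that the intervals of the first kind are disjoint.

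The two indicators agree unless one of the following occurs: some interval is longer than $\ell$; some $y_i$ is within $\ell$ of $\partial\Omega$; or some $y_i\notin\Omega$ is within $\ell$ of another $y_j$. Dominate the kernels by $|g|^{\otimes r}$. The $r$-th term then contributes at most $(\Im\la)^{-r}\,r\,(e^{-\ell\Im\la}+\pi_\ell^{1/2})/r!$. Summing over $r$ gives the claim, and the same computation applies to $u^{\otimes r}$.
\end{proof}

\subsection{The classical field}
\begin{prop}[Classical realization]\label{prop:field}
Let $t=t_N\to\infty$. There are random $u_N\in H^1$, with $\|u_N\|_2\le1$, such that:
\begin{enumerate}
\item[(a)] $\E\|u_N\|_{H^1}^2\le C$ and $\E K_t(u_N)\le\langle(D-x/2t)^2\rangle+o(1)$, where $C$ depends only on $\phi_0$;
\item[(b)] \eqref{eq:main} holds with $u_N$ in place of $U_N$;
\item[(c)] $|a_0(\la)|-o_P(1)\le|a(\la;u_N)|\le e^{1/\Im\la}|a_0(\la)|+o_P(1)$ for every $\la\in\C_+$;
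\item[(d)] if $t=o(N)$, then $\Tr|\gamma_N^{(k)}(t)-\E P_{u_N}^{\otimes k}|\to0$ for all $k\ge1$.
\end{enumerate}
\end{prop}
\begin{proof}
If $t=o(N)$, choose $L$ with $t\ll L\ll N$. Otherwise set $L=0$. Choose integers $M\to\infty$ with $M(L+M^2)=o(N)$.

\emph{Step 1: locating the dense regions.} Sample the positions $y=(y_1,\dots,y_M)$ of the last $M$ particles from $|\Phi_N(t)|^2$. Let $\Phi_y$ be the normalized conditional wave function of the other particles. It is symmetric, and its reduced density matrices satisfy $\E\gamma_y^{(k)}=\gamma_N^{(k)}(t)$.

Let $\rho$ be independent and uniform on $[M,2M]$. Let $\Omega$ be the $\rho$-neighborhood of $[-L,L]\cup\{y_1,\dots,y_M\}$. For $\ell<M$,
\begin{equation}\label{eq:pi}
\E\,\pi_\ell\le\frac{2\ell}M+\frac1{M+1}.
\end{equation}
The first term comes from averaging over $\rho$. For the second, suppose that $x_1\notin\Omega$ and $|x_1-x_2|\le\ell$. Then $x_2$ is the only one of the exchangeable points $x_2,y_1,\dots,y_M$ within distance $\ell$ of $x_1$.

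\emph{Step 2: de Finetti in $\Omega$.} Partition $\Omega$ into $d=o(N)$ intervals of length at most $1/M$. Let $\Pi$ project onto the corresponding step functions. By Poincar\'e's inequality and \eqref{eq:virial}, $\E\Tr(1_\Omega-\Pi)\gamma_y^{(1)}\le CM^{-2}$.

Measure the number $n$ of particles in the range of $\Pi$, and trace out the other particles. This leaves a bosonic $n$-particle state $\sigma$ on $\C^d$. By \cite{CKMR}, there is a random unit vector $w\in\C^d$ with $\Tr|\sigma^{(k)}-\E P_w^{\otimes k}|\le4kd/n$ for all $k\le n$. Set $u^0=\sqrt{n/N}\,w$. The operator $\Pi^{\otimes k}\gamma_y^{(k)}\Pi^{\otimes k}$ is the average over $n$ of $\binom nk\binom{N-M}k^{-1}\sigma^{(k)}$ (see \cite{LNR}). Hence
\begin{equation}\label{eq:dF}
\E\Tr\big|1_\Omega^{\otimes k}\gamma_y^{(k)}1_\Omega^{\otimes k}-\E\big(P_{u^0}^{\otimes k}\,\big|\,y,\rho\big)\big|\to0 .
\end{equation}
Together with \eqref{eq:pi}, this gives (b) for $u^0$. Together with the bound on $\langle x^2\rangle$, it gives (d) for $u^0$.

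\emph{Step 3: the Wronskian.} Let $A$ be the quantization of $a(\la;1_\Omega u)$, and let $E=\exp(-\wh{h_\Omega})$. Then $E$ commutes with $A$ and $A^*$. Also $\|E\|\le1$ and $\|E^{-1}\|\le e^{1/\Im\la}$. By \eqref{eq:wick}, \eqref{eq:conc}, \eqref{eq:pi}, and Lemma~\ref{lem:dilute},
\[
\E\|(a_0(\la)-EA)\Phi_y\|^2\to0 .
\]
Apply a polynomial in $A$ and $A^*$ to this vector and use \eqref{eq:dF}. With $\alpha=a(\la;u^0)$, we obtain for every polynomial $f=f(\alpha,\bar\alpha)$ that
\[
|a_0|^2\,\E|f|^2-o(1)\le\E|f\alpha|^2\le e^{2/\Im\la}|a_0|^2\,\E|f|^2+o(1).
\]
Since $|\alpha|\le1$, this extends to all continuous $f$. That proves (c) for $u^0$.

\emph{Step 4: smoothing.} Let $Q=\varphi(D/\Lambda)\varphi(x/\Lambda t)$ and $u_N=Qu^0$. Let $B$ be one of the operators $Q^*D^2Q$, $Q^*(D-x/2t)^2Q$, and $|1-Q|^2$. For fixed $\Lambda$, it is nonnegative and bounded uniformly in $N$. It is also approximated in norm, uniformly in $N$, by operators of finite range. The terms $1_\Omega B1_{\Omega^c}$ are therefore negligible by \eqref{eq:pi}, and \eqref{eq:dF} gives
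\[
\E\langle u^0,Bu^0\rangle\le\langle B\rangle+o(1).
\]
The commutators of $Q$ with $D$ and with $x/2t$ are $O(1/t)$. By \eqref{eq:virial}, $\langle|1-Q|^2\rangle\le C\Lambda^{-2}$. Letting $\Lambda\to\infty$ slowly enough, we obtain (a) and $\E\|u_N-u^0\|_2^2\to0$. So (b)--(d) pass from $u^0$ to $u_N$.
\end{proof}

Call a bounded $k$-body operator $B$, $k\ge2$, \emph{local} if $\|B-\chi_RB\chi_R\|\to0$ as $R\to\infty$. By (b), expectations of local operators can be computed from $u_N$. By (a) and \eqref{eq:moll}, the same is true of $\delta(x_1-x_2)$. Thus
\begin{equation}\label{eq:transfer}
V_N(t_N)=\E V(u_N)+o(1),\qquad\E G_{t_N}(u_N)\le G_N(t_N)+o(1).
\end{equation}

\section{Classical estimates}\label{sec:cl}
\subsection{Time averages of the potential energy}
\begin{lemma}[Darboux inequality]\label{lem:darboux}
Let $\|u\|_2\le1$, and suppose that $a(\cdot\,;u)$ has distinct zeros $z_1',\dots,z_J'$. Then, for all $T>0$,
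\[
\int_0^TV(S_su)\,ds\ge\frac43T\sum_j(\Im z_j')^3-2J .
\]
\end{lemma}
\begin{proof}
The left side and the zeros depend continuously on $u\in L^2$, so we may take $u$ Schwartz. Remove one eigenvalue as in Proposition~\ref{prop:known}(iv). Put $\sigma=(|\psi_1|^2-|\psi_2|^2)/|\psi|^2$, so that $\sigma(\mp\infty)=\pm1$. From \eqref{eq:ZS},
\[
|u-\tilde u|^2=\eta^2(1-\sigma^2),\qquad|u|^2-|\tilde u|^2=-\eta\sigma' .
\]
Both $u$ and $\tilde u$ solve \eqref{eq:NLS}, so
\begin{align*}
\frac d{dt}\Im\int\bar u\tilde u&=-\int(|u|^2-|\tilde u|^2)\big(|u|^2+|\tilde u|^2-|u-\tilde u|^2\big)\\
&=V(\tilde u)-V(u)+\eta^3\int_{-1}^1(1-\sigma^2)\,d\sigma=V(\tilde u)-V(u)+\frac43\eta^3 .
\end{align*}
Integrate in time and use $|\int\bar u\tilde u|\le1$. Repeat this for the other eigenvalues, and discard the last potential energy, which is nonnegative.
\end{proof}

\begin{lemma}[Polynomial corrector]\label{lem:corrector}
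Let $T,\ep>0$. There is a real polynomial $\Theta(u)=\sum_{k\ge2}\langle u^{\otimes k},B_ku^{\otimes k}\rangle$ such that, for all $u\in H^1$ with $\|u\|_2\le1$,
\[
\Big|\dot\Theta(u)+V(u)-\frac1T\int_0^TV(S_su)\,ds\Big|\le\ep\big(1+\|u\|_{H^1}^2\big).
\]
The kernel of each $B_k$ is a Schwartz function of the differences of its arguments.
\end{lemma}
\begin{proof}
Let $Q=\varphi(D/\Lambda)$. Let $S^\Lambda$ be the mass-preserving flow of $X^\Lambda(u)=iu''+2iQ(|Qu|^2Qu)$, and set
\[
\Theta^\Lambda(u)=\int_0^T(1-s/T)\,V(QS_s^\Lambda u)\,ds .
\]
Integration by parts in $s$ gives
\[
d\Theta^\Lambda(u)X^\Lambda(u)+V(Qu)=\frac1T\int_0^TV(QS^\Lambda_su)\,ds .
\]
The $L^2$ Strichartz theory \cite[Chapter 3]{Tao} applies uniformly in $\Lambda$. On the unit ball it gives
\[
\|d\Theta^\Lambda(u)\|_{L^2}\le C_T,\qquad\|QS^\Lambda_su-S_su\|_{L^4([0,T]\times\R)}\le C_T\Lambda^{-1}\|u\|_{H^1}.
\]
Since $\|u\|_\infty^2\le\|u\|_{H^1}$, we also have
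\[
\|X(u)-X^\Lambda(u)\|_2+|V(u)-V(Qu)|\le C\Lambda^{-1}\|u\|_{H^1}^2 .
\]
So $\Theta^\Lambda$ satisfies the inequality with $\ep/2$ when $\Lambda$ is large.

The functional $\Theta^\Lambda$ depends only on frequencies in the support of $\varphi$. In its definition we may therefore replace $\partial_x^2$ by a Fourier multiplier in $C_c^\infty$. The vector field is then a polynomial on $L^2$. Its Euler polygons are polynomials in $u$, and they converge to the flow in $C^1$ on the unit ball. Insert them into a Riemann sum for $\Theta^\Lambda$. The resulting polynomials have kernels of the stated form. Their gradients converge uniformly in $L^2$ and have frequencies in a fixed compact set, so they can be paired with $X(u)$. A fine enough discretization gives $\Theta$.
\end{proof}

\subsection{Rigidity}
We call a bounded sequence $u_n\in H^1$ \emph{resolved} if
\begin{equation}\label{eq:resolved}
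u_n=\sum_{i=1}^Iu^i(\cdot-x_n^i)+w_n,\qquad\|w_n\|_\infty\to0,\qquad|x_n^i-x_n^{i'}|\to\infty\ \ (i\ne i'),
\end{equation}
where the $u^i$ are multisolitons whose sets of eigenvalues partition $\{z_1,\dots,z_J\}$. For such a sequence we write $h_n^\mp(\la,y)=\langle w_n^\mp,gw_n^\mp\rangle$, where $w_n^-=1_{x<y}w_n$ and $w_n^+=1_{x>y}w_n$.

\begin{prop}[Near minimizers of $G_t$]\label{prop:rigid}
Let $t_n\to\infty$, and let $\|u_n\|_{H^1}$ and $K_{t_n}(u_n)$ be bounded. Suppose that
\[
|a_0(\la)|-o(1)\le|a(\la;u_n)|\le e^{1/\Im\la}|a_0(\la)|+o(1)\qquad(\la\in\C_+).
\]
Then $\liminf G_{t_n}(u_n)\ge0$. If $G_{t_n}(u_n)\to0$, then a subsequence is resolved, and $x_n^i/2t_n\to v_j$ whenever $z_j$ is an eigenvalue of $u^i$. If moreover $a(\cdot\,;u_n)\to a_0$ and $y_n/2t_n\to v$, then
\begin{equation}\label{eq:dust}
h_n^-(\la,y_n)-h_n^+(\la,y_n)\to\int\frac{i\,\sgn(v-p)}{\la-p}\,d\nu_0(p).
\end{equation}
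\end{prop}
\begin{proof}
Pass to a subsequence with a profile decomposition \cite{HK}. Thus $u_n(\cdot+x_n^i)\rightharpoonup u^i$ in $H^1$, and the centers diverge from one another. The remainder after $I$ profiles tends to zero in $L^\infty$ as $n\to\infty$ and then $I\to\infty$. Since $\|xu_n\|_2\le Ct_n$, we may assume that $x_n^i/2t_n\to\xi^i\in\R$ for each nonzero profile.

Apply Lemma~\ref{lem:dilute} with $\Omega=\bigcup_{i\le I}[x_n^i-R,x_n^i+R]$. Let $n$, $R$, $I$, $\ell$ tend to infinity in this order. Along a subsequence,
\begin{equation}\label{eq:factor}
a(\la;u_n)\to e^{-h(\la)}\prod_ia(\la;u^i),\qquad0\le\Re h(\la)\le C/\Im\la .
\end{equation}
Hence the zeros of the functions $a(\cdot\,;u^i)$ are simple and partition $\{z_1,\dots,z_J\}$. Also $|a(\cdot\,;u^i)|\ge|a_0|$, and $|a_0|$ is bounded below near $\R$. So each $\nu_{u^i}$ has a bounded density.

We have $V(u_n)\to\sum_iV(u^i)$. Weak lower semicontinuity of the kinetic term and \eqref{eq:trace} now give
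\[
\liminf G_{t_n}(u_n)\ge\sum_i\Big(\sum_{j:\,a(z_j;u^i)=0}2\eta_j(v_j-\xi^i)^2+\int(p-\xi^i)^2d\nu_{u^i}(p)\Big)\ge0 .
\]
Suppose that the left side is zero. Then every $\nu_{u^i}$ vanishes, since it has no atom, and $v_j=\xi^i$ for each eigenvalue $z_j$ of $u^i$. By Proposition~\ref{prop:known}(i)--(ii), the sequence is resolved. Equality in the kinetic term also gives $K_{t_n}(w_n)\to0$.

For the last assertion, note that $h=\lim\langle w_n,gw_n\rangle$. If $a(\cdot\,;u_n)\to a_0$, then $h(\la)=\int i(\la-p)^{-1}d\nu_0$. The resolvent identity and $K_{t_n}(w_n)\to0$ imply
\[
\big\|gw_n-i(\la-x/2t_n)^{-1}w_n\big\|_2\to0 .
\]
The distribution of $x/2t_n$ under $|w_n|^2dx$ therefore converges to $\nu_0$. Since $\|w_n\|_\infty\to0$, we have $h_n^\mp=\langle w_n^\mp,gw_n\rangle+o(1)$. As $\nu_0$ has no atoms, \eqref{eq:dust} follows.
\end{proof}

\begin{lemma}[Matching with a multisoliton]\label{lem:match}
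Let $\zeta_n\to z$ and $U_n=\U(\zeta_n,b_n)$.
\begin{enumerate}
\item[(a)] A subsequence of $U_n$ is resolved. Its remainder tends to zero in $L^2$, and the profile carrying $z_j$ is at bounded distance from $\log|b_{n,j}|/\Im\zeta_{n,j}$.
\item[(b)] Let $u_n$ be resolved. Let $y_{n,j}\in\R$, and let $|\beta_{n,j}|$ be bounded above and below. Suppose that, for every $j$,
\begin{align}
m^-(y_{n,j},z_j;u_n)&=\beta_{n,j}\,m^+(y_{n,j},z_j;u_n)+o(1),\label{eq:m1}\\
b_{n,j}e^{i\zeta_{n,j}y_{n,j}}&=\beta_{n,j}\exp\big((h_n^--h_n^+)(z_j,y_{n,j})\big)+o(1).\label{eq:m2}
\end{align}
Then $\|u_n-w_n-U_n\|_2\to0$, and hence $\|u_n-U_n\|_4\to0$.
\item[(c)] If $y_{n,j}$ is the center of the profile of $u_n$ carrying $z_j$, then \eqref{eq:m1} holds for some such $\beta_{n,j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:trace}, $U_n$ is bounded in $H^1$. By \eqref{eq:factor}, its profiles share out the eigenvalues $z_j$. Their total mass is therefore at least $2\sum\eta_j=\lim\|U_n\|_2^2$. So they are multisolitons, and the remainder tends to zero in $L^2$.

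Now take any resolved sequence $u_n$ and any points $y_n$. Along a subsequence, $u_n(\cdot+y_n)$ has a weak limit $u$, which is zero or a translate of a profile. Apply the argument for \eqref{eq:factor} to the two half-lines $|x-y_n|>R$. Solve \eqref{eq:ZS} across the remaining interval, and let $R\to\infty$. This gives
\begin{equation}\label{eq:jost}
m^\mp(y_n,\la;u_n)=B^\mp(\la)\,e^{-h_n^\mp(\la,y_n)}\,m^\mp(0,\la;u)+o(1).
\end{equation}
Here $B^\mp$ is the product of the $a(\cdot\,;u^i)$ for which $x_n^i-y_n\to\mp\infty$. Part (c) follows, because then $B^\mp(z_j)\ne0$.

Differentiating $a=\det(m^-,m^+)$ in $\la$ gives $|\partial_\la a|\le C(|m^-|+|m^+|)$. Since $z_j$ is a simple zero of the limit, both sides of \eqref{eq:m1} are bounded away from zero. By \eqref{eq:jost}, the limit $u$ at $y_{n,j}$ has the eigenvalue $z_j$. Its norming constant is
\[
\lim\beta_{n,j}\,e^{h_n^--h_n^+}B^+(z_j)/B^-(z_j).
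\]
The same reasoning applies to $U_n$, with $h_n^\mp\to0$, at any points where $|b_{n,j}e^{i\zeta_{n,j}y}|$ is bounded above and below. This completes the proof of (a).

In the setting of (b), both sequences therefore carry $z_j$ at bounded distance from $y_{n,j}$. They group and order the eigenvalues in the same way, so they have the same factors $B^\mp$. By \eqref{eq:m2}, their profiles have the same norming constants, and hence coincide.
\end{proof}

We shall apply the last two results to random fields, with boundedness replaced by tightness and convergence by convergence in probability. This is legitimate: otherwise we could select a sequence of realizations that contradicts the deterministic statement.

\section{The functional $G_N$}\label{sec:G}
\begin{prop}[Decay of $G_N$]\label{prop:G}
For every sequence $t_N\to\infty$, we have $\limsup G_N(t_N)\le0$.
\end{prop}
\begin{proof}
Fix $T$ and $\ep$, and take $\Theta$ from Lemma~\ref{lem:corrector}. The function $\Theta_N(t)=\sum_k\Tr B_k\gamma_N^{(k)}(t)$ is bounded uniformly in $N$ and $t$. The Schr\"odinger equation and \eqref{eq:virial} give
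\[
\frac d{dt}\Tr B_k\gamma_N^{(k)}=i\sum_{j=1}^k\Tr[D_j^2,B_k]\gamma_N^{(k)}-2i\sum_{j=1}^k\Tr[\delta(x_j-x_{k+1}),B_k]\gamma_N^{(k+1)}+O(1/N).
\]
After $\delta$ is mollified using \eqref{eq:moll}, all operators on the right are local. Along any sequence of times $s_N\to\infty$, Proposition~\ref{prop:field} therefore gives $\Theta_N'(s_N)=\E\dot\Theta(u_N)+o(1)$.

By Proposition~\ref{prop:field}(c) and Hurwitz's theorem, $a(\cdot\,;u_N)$ has zeros $z_j+o_P(1)$. Lemmas~\ref{lem:darboux} and~\ref{lem:corrector} and \eqref{eq:transfer} yield
\[
\Theta_N'(s_N)+V_N(s_N)\ge\E\,\frac1T\int_0^TV(S_su_N)\,ds-C\ep-o(1)\ge2\mathcal E-\frac{2J}T-C\ep-o(1),
\]
where $C$ depends only on $\phi_0$. Put $\ep'=2J/T+(C+1)\ep$. Since $s_N$ was arbitrary, there are $N_0$ and $s_0$ such that
\[
2\mathcal E-V_N(s)\le\Theta_N'(s)+\ep'\qquad(N\ge N_0,\ s\ge s_0).
\]
Multiply by $s$, use \eqref{eq:virial}, and integrate by parts. We get
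\[
t^2G_N(t)\le C_{T,\ep}(1+t)+\tfrac12\ep't^2\qquad(N\ge N_0,\ t\ge s_0).
\]
Since $\ep'$ can be made arbitrarily small, the proposition follows.
\end{proof}

\section{Proofs of Theorem~\ref{thm:res} and Theorem~\ref{thm:law}}\label{sec:proofs}
\begin{proof}[Proof of Theorem~\ref{thm:res}]
Take $u_N$ from Proposition~\ref{prop:field}. On the unit ball $V\le K_t^{1/2}$, so $G_t$ is bounded below uniformly. By Proposition~\ref{prop:rigid}, $G_{t_N}(u_N)\ge-o_P(1)$. By \eqref{eq:transfer} and Proposition~\ref{prop:G}, $\E G_{t_N}(u_N)\le o(1)$. Hence
\begin{equation}\label{eq:Gzero}
G_{t_N}(u_N)=o_P(1).
\end{equation}
Apply Proposition~\ref{prop:rigid} and Lemma~\ref{lem:match}(b)--(c), with $\zeta_n=z$ and with $b_n$ defined by \eqref{eq:m2}. We obtain
\[
\inf_{b'}\Big(\|u_N-\U(z,b')\|_4+\sum_j\Big|\frac{\log|b_j'|}{2\eta_jt_N}-v_j\Big|\Big)=o_P(1).
\]
Choose an almost minimizer $b_N$ from a countable dense set. By Young's inequality,
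\[
\|\chi_R(f_1\otimes f_2)\|_2^2\le2R\|f_1\|_4^2\|f_2\|_4^2 .
\]
Therefore $\|\chi_R(u_N^{\otimes k}-U_N^{\otimes k})\|_2=o_P(1)$ for $k\ge2$. Proposition~\ref{prop:field}(b) now gives \eqref{eq:main}.
\end{proof}

For the second theorem we introduce the operators
\[
\wh\zeta_j=z_j-\wh a(z_j)/a_0'(z_j),\qquad\wh e_j=\wh a'(z_j)-a_0'(z_j),
\]
where the prime denotes $\partial_\la$. They are normal, and they commute with one another and with $H$.

\begin{lemma}[Fluctuations of the eigenvalues]\label{lem:clt}
In the state $\Phi=\phi_0^{\otimes N}$, the joint law of $\sqrt N(\wh\zeta-z)$ converges to that of $\Xi$. The vector $\Re\Xi$ is nondegenerate.
\end{lemma}
\begin{proof}
The first claim is a central limit theorem for quantum U-statistics (cf.\ \cite{GB}). Let $l$ be a real linear form and $\wh Y=l(\wh\zeta-z)$. Put $\xi=(1-P_{\phi_0})\nabla_{\bar u}Y(\phi_0)$, so that $\|\xi\|_2^2$ is the variance \eqref{eq:cov}. Let $\mathsf C=\sum_i(|\xi\rangle\langle\phi_0|)_i$.

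Expand each $Y_{r,r}\phi_0^{\otimes r}$ according to the number of factors orthogonal to $\phi_0$. In the part with at least two such factors, two $r$-tuples of particles give orthogonal vectors unless they share two particles. Hence $\wh Y\Phi=N^{-1}\mathsf C\Phi+O(1/N)$.

Next, $\mathsf C^*\Phi=0$, and $[\wh Y,\mathsf C]$ is a Wick operator whose symbol equals $\|\xi\|_2^2$ at $\phi_0$. For $f(s)=\langle\Phi,e^{is\sqrt N\wh Y}\Phi\rangle$, Duhamel's formula and \eqref{eq:wick} give
\[
f'(s)=iN^{-1/2}\big\langle\Phi,[e^{is\sqrt N\wh Y},\mathsf C]\Phi\big\rangle+o(1)=-s\|\xi\|_2^2f(s)+o(1),
\]
locally uniformly in $s$. This proves the convergence.

By Proposition~\ref{prop:known}(iv), we can remove $z_j$ from $\phi_0$ and add back $z_j+s$, for real $s$. This is a smooth curve on the unit sphere that changes only the eigenvalue $z_j$. The differentials of the $v_j$ on the sphere are therefore linearly independent, so $\Re\Xi$ is nondegenerate.
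\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
Choose $\ep=\ep_N$ with $N^{-1}\ll\ep\ll\min(t_N^{-1},N^{-1/2})$.

\emph{Step 1: conditioning on the eigenvalues.} Project $\phi_0^{\otimes N}$ onto the spectral subspace where $|\wh\zeta-z|^2+\sum_j|\wh e_j|^2\le\ep$, and normalize. By \eqref{eq:conc}, the resulting vector $\Psi$ is within $o(1)$ of $\phi_0^{\otimes N}$. Fix a real $\theta\in C_c^\infty(\C^J)$ with $\int\theta^2=1$, and put
\[
\theta_\zeta=\ep^{-J}\theta\big((\wh\zeta-\zeta)/\ep\big),\qquad\Psi_\zeta(t)=e^{-itH_N}\theta_\zeta\Psi/\|\theta_\zeta\Psi\| .
\]
Let $\zeta=\zeta_N$ have the law $\|\theta_\zeta\Psi\|^2d\zeta$. By Lemma~\ref{lem:clt}, $\sqrt N(\zeta-z)\to\Xi$ in law. A Taylor expansion at $z_j$ on the joint spectrum gives, for all $t$,
\begin{equation}\label{eq:small}
\|\wh a(\zeta_j)\Psi_\zeta(t)\|+\|\wh a(\zeta_j)^*\Psi_\zeta(t)\|+\|\,|\wh e_j|^2\Psi_\zeta(t)\|\le C\ep .
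\end{equation}
By Plancherel's theorem and \eqref{eq:wick}, every gauge invariant symbol $F$ satisfies
\[
\int\theta_\zeta\wh F\theta_\zeta\,d\zeta=\int|\mathcal F\theta(s)|^2e^{is\cdot\wh\zeta/\ep}\,\wh F\,e^{-is\cdot\wh\zeta/\ep}\,ds=\wh F+O\Big(\frac{\|F\|_*}{N\ep}\Big),
\]
where $\mathcal F$ is the unitary Fourier transform on $\C^J=\R^{2J}$. So the reduced density matrices of $\Psi_\zeta(t)$, averaged over $\zeta$, equal $\gamma_N^{(k)}(t)$ up to $o(1)$ in trace norm.

We may therefore carry out Steps 2 and 4 of Proposition~\ref{prop:field} with $\Omega=[-L,L]$ and with $\Psi_\zeta(t_N)$ in place of $\Phi_y$. This gives a field $u_N$ coupled to $\zeta$. On average over $\zeta$, its conditional moments approximate the reduced density matrices of $\Psi_\zeta(t_N)$ in trace norm. It satisfies (a), (b), and (d). By (d) and \eqref{eq:conc}, $a(\la;u_N)=a_0(\la)+o_P(1)$, so it also satisfies (c). Thus \eqref{eq:Gzero} holds.

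\emph{Step 2: operators for the norming constants.} Fix $j$, and put $\la=\zeta_j$ and $y=y_j(t)=2t\Re\la$. Let $f\in C_c^\infty$ be a probability density supported near $0$, and define
\[
W^\mp=e^{\pm i\la y/2}\int f(x-y)\psi^\mp(x,\la)\,dx=\mathsf T\,m^\mp(y,\la),\qquad\mathsf T=\int f(x-y)T(x,y)\,dx .
\]
We fix the support of $f$ so small that $\mathsf T$ is invertible as a matrix of symbols. All bounds below are uniform in $t$ and $\zeta$. Set
\[
\mathsf d=\sum_{\pm,\alpha}(\wh W_\alpha^\pm)^*\wh W_\alpha^\pm+|\wh e_j|^2,\qquad
\mathsf p_j=\mathsf d^{-1}\sum_\alpha(\wh W_\alpha^-)^*\wh W_\alpha^-,\qquad
\mathsf s_j=\mathsf d^{-1}\sum_\alpha(\wh W_\alpha^+)^*\wh W_\alpha^- .
\]

We check that $\mathsf d^{-1}$ is bounded. Differentiating $a=\det(m^-,m^+)$ expresses $a'(\la)$ as a combination of the $W_\alpha^\pm$ with symbols as coefficients. Also $\wh a'(\la)=a_0'(z_j)+\wh e_j+o(1)$ in norm, and $a_0'(z_j)\ne0$. By \eqref{eq:wick}, $\mathsf d\ge c>0$ for large $N$ on the sectors with $N+O(1)$ particles.

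\emph{Step 3: their evolution.} Let $\mathcal D=\partial_t+i[H,\cdot\,]$. Lemma~\ref{lem:lax} and the identity $\la(2\Re\la-\la)=|\la|^2$ give
\[
\mathcal D\wh W^\mp=\wh Z^\mp\pm\tfrac i2|\la|^2\wh W^\mp,\qquad Z^\mp=\mathsf T_1m^\mp(y,\la).
\]
Here $\mathsf T_1=\int\big(f(x-y)\mathsf V-2\Re\la\,f'(x-y)\big)T(x,y)\,dx$. It is a matrix of symbols, and it is the same for both signs.

Let $Y$ and $\tilde Y$ be any components of $W$ or $Z$. Then $Y^-\tilde Y^+-Y^+\tilde Y^-$ equals $\det(m^-,m^+)=a(\la)$ times a symbol. Modulo $a(\la)$ and $\overline{a(\la)}$, we may therefore exchange the superscripts of two unconjugated factors, or of two conjugated factors. Writing $|W|^2=|W^-|^2+|W^+|^2$, we find for either sign that
\[
|W|^2\big(\overline{Z^\pm}\cdot W^-+\overline{W^\pm}\cdot Z^-\big)\equiv\big(\overline{W^\pm}\cdot W^-\big)\,2\Re\big(\overline{W^-}\cdot Z^-+\overline{W^+}\cdot Z^+\big).
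\]

We have $\mathcal D(\mathsf d^{-1})=-\mathsf d^{-1}(\mathcal D\mathsf d)\mathsf d^{-1}$. By \eqref{eq:wick}, all the factors involved, including $\mathsf d^{-1}$, commute up to $O(1/N)$. It follows that, up to $O(1/N)$, both $\mathcal D\mathsf p_j$ and $\mathcal D\mathsf s_j-i|\zeta_j|^2\mathsf s_j$ are sums of bounded operators multiplied on the right by $\wh a(\zeta_j)$, $\wh a(\zeta_j)^*$, or $|\wh e_j|^2$.

Let $\mathsf X(t)$ be one of the number-preserving operators
\[
\mathsf p_j,\qquad e^{-i(|\zeta_j|^2-|\zeta_l|^2)t}\,\mathsf s_l^*\mathsf s_j\qquad(1\le j,l\le J).
\]
By \eqref{eq:small}, $\|(\mathcal D\mathsf X)\Psi_\zeta(t)\|\le C\ep$. For any constant $c$, Duhamel's formula gives
\begin{equation}\label{eq:duh}
\|(\mathsf X(t_N)-c)\Psi_\zeta(t_N)\|\le\|(\mathsf X(0)-c)\Psi_\zeta(0)\|+C\ep t_N .
\end{equation}
At $t=0$, $u=\phi_0$, and $\la=z_j$, we have $W^-=b_jW^+$. Accordingly we take
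\[
c=\frac{|b_j|^2}{1+|b_j|^2}\qquad\text{and}\qquad c=\frac{b_j\bar b_l}{(1+|b_j|^2)(1+|b_l|^2)},
\]
respectively. After clearing denominators, Step 1 shows that the right side of \eqref{eq:duh} tends to zero in mean square.

\emph{Step 4: conclusion.} Clear the denominators on the left of \eqref{eq:duh} and pass to $u_N$. The classical expressions corresponding to $\mathsf X(t_N)$, evaluated at $u_N$, then converge in probability to the constants $c$.

The relations for $\mathsf p_j$ and $\mathsf s_j^*\mathsf s_j$ give asymptotic equality in Cauchy--Schwarz for $W^-$ and $W^+$. The relations with $j\ne l$ fix the relative phases. Since $\mathsf T$ is invertible and $\zeta\to z$, there is a random phase $\vartheta$ such that
\[
m^-(y_j,z_j;u_N)=e^{i\vartheta}b_je^{i|\zeta_j|^2t_N}m^+(y_j,z_j;u_N)+o_P(1)\qquad(1\le j\le J).
\]
This is \eqref{eq:m1}. Next, $-\zeta_j^2t_N+\zeta_jy_j=|\zeta_j|^2t_N$. By \eqref{eq:dust} and \eqref{eq:bplus}, condition \eqref{eq:m2} therefore holds for the multisoliton $e^{i\vartheta}U_N$, where $U_N=\U(\zeta,b^+e^{-i\zeta^2t_N})$.

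Proposition~\ref{prop:rigid} and Lemma~\ref{lem:match} give $\|u_N-e^{i\vartheta}U_N\|_4=o_P(1)$, and \eqref{eq:main} follows as before. If $\phi_0$ is a multisoliton, then $2\sum\eta_j=1$, so the remainder in \eqref{eq:resolved} has vanishing mass. Then $\|u_N-e^{i\vartheta}U_N\|_2=o_P(1)$, and property (d) gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
We first treat the classical solution. Apply Lemma~\ref{lem:darboux} on $[s,t]$ and integrate in $s$. This gives $\int_0^tsV(\phi(s))\,ds\ge\mathcal Et^2-2Jt$. The classical virial identity then yields $G_t(\phi(t))\le C/t$ for $t\ge1$. By Proposition~\ref{prop:rigid} and Lemma~\ref{lem:match},
\[
\big\|\phi(t)-\U(z,b^+e^{-iz^2t})\big\|_4\to0,
\]
in agreement with \cite{BJM}. The difference is zero if $\phi_0$ is a multisoliton.

Suppose that $t_N\to\infty$ and $t_N=o(\sqrt N)$. Then $t_N(\zeta_N-z)=o_P(1)$, and Lemma~\ref{lem:match} gives
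\[
\big\|U_N-\U(z,b^+e^{-iz^2t_N})\big\|_2=o_P(1).
\]
Theorem~\ref{thm:law} gives the asserted convergence along $t_N$. Bounded times are covered by \cite[Theorem 1.1]{Ros}, which proves \eqref{eq:chaos} locally uniformly in $t$ for $\phi_0\in H^2$. This proves sufficiency.

If $T_N\ne o(\sqrt N)$, then $t_N=s\sqrt N\le T_N$ along a subsequence, for some $s>0$. By Lemma~\ref{lem:match}(a), $U_N$ is concentrated within bounded distance of the points $2t_N\Re\zeta_{N,j}$. Also $F=\chi_1U_N^{\otimes2}$ has norm bounded below.

Let $F'$ be an independent copy of $F$. The displacements $2t_N(\Re\zeta_N-v)$ converge in law to the nondegenerate Gaussian vector $2s\Re\Xi$. With probability bounded below, all centers of $F$ are therefore so far from those of $F'$ that $|\langle F,F'\rangle|\le\frac12\|F\|\|F'\|$. For $\Gamma=\E P_F$ we obtain
\[
(\Tr\Gamma)^2-\Tr\Gamma^2=\E\big(\|F\|^2\|F'\|^2-|\langle F,F'\rangle|^2\big)\ge c>0 .
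\]
By \eqref{eq:main}, $\chi_1\gamma_N^{(2)}(t_N)\chi_1$ stays away from all operators of rank at most one. Both forms of mean-field convergence therefore fail.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABGT} R. Adami, C. Bardos, F. Golse, and A. Teta, \emph{Towards a rigorous derivation of the cubic NLSE in dimension one}, Asymptot. Anal. 40 (2004).
\bibitem{AB} Z. Ammari and S. Breteaux, \emph{Propagation of chaos for many-boson systems in one dimension with a point pair-interaction}, Asymptot. Anal. 76 (2012).
\bibitem{AN} Z. Ammari and F. Nier, \emph{Mean field limit for bosons and infinite dimensional phase-space analysis}, Ann. Henri Poincar\'e 9 (2008).
\bibitem{BC} R. Beals and R. Coifman, \emph{Scattering and inverse scattering for first order systems}, Comm. Pure Appl. Math. 37 (1984).
\bibitem{BBM} N. Benedikter, C. Boccato, and U. Morellini, \emph{Norm approximation with linear growth of error for bosonic dynamics in the mean-field regime}, arXiv:2611.23493.
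\bibitem{BJM} M. Borghese, R. Jenkins, and K. McLaughlin, \emph{Long time asymptotic behavior of the focusing nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e C 35 (2018).
\bibitem{CKMR} M. Christandl, R. K\"onig, G. Mitchison, and R. Renner, \emph{One-and-a-half quantum de Finetti theorems}, Comm. Math. Phys. 273 (2007).
\bibitem{DL} C. Dietze and J. Lee, \emph{Uniform in time convergence to Bose--Einstein condensation for a weakly interacting Bose gas with an external potential}, arXiv:2206.15279.
\bibitem{FT} L. Faddeev and L. Takhtajan, \emph{Hamiltonian Methods in the Theory of Solitons}, Springer, 2007.
\bibitem{GV} J. Ginibre and G. Velo, \emph{On a class of nonlinear Schr\"odinger equations. II}, J. Funct. Anal. 32 (1979).
\bibitem{GB} M. Gu\c t\u a and C. Butucea, \emph{Quantum U-statistics}, J. Math. Phys. 51 (2010).
\bibitem{Gut} E. Gutkin, \emph{Quantum nonlinear Schr\"odinger equation: two solutions}, Phys. Rep. 167 (1988).
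\bibitem{HO} G. Heckman and E. Opdam, \emph{Yang's system of particles and Hecke algebras}, Ann. of Math. 145 (1997).
\bibitem{HK} T. Hmidi and S. Keraani, \emph{Blowup theory for the critical nonlinear Schr\"odinger equations revisited}, Int. Math. Res. Not. (2005).
\bibitem{KT18} H. Koch and D. Tataru, \emph{Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension}, Duke Math. J. 167 (2018).
\bibitem{KT24} H. Koch and D. Tataru, \emph{Multisolitons for the cubic NLS in 1-d and their stability}, Publ. Math. IH\'ES 139 (2024).
\bibitem{LH} Y. Lai and H. Haus, \emph{Quantum theory of solitons in optical fibers. II}, Phys. Rev. A 40 (1989).
\bibitem{LNR} M. Lewin, P. T. Nam, and N. Rougerie, \emph{Derivation of Hartree's theory for generic mean-field Bose systems}, Adv. Math. 254 (2014).
\bibitem{Mar} O. Marchukov et al., \emph{Quantum fluctuations of the center of mass and relative parameters of nonlinear Schr\"odinger breathers}, Phys. Rev. Lett. 125 (2020).
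\bibitem{McG} J. McGuire, \emph{Study of exactly soluble one-dimensional $N$-body problems}, J. Math. Phys. 5 (1964).
\bibitem{NRS} P. T. Nam, S. Rademacher, and A. Soffer, \emph{Dispersive estimates and long-time validity for Bogoliubov dynamics of interacting Bose gases}, arXiv:2511.12748.
\bibitem{Ros} M. Rosenzweig, \emph{The mean-field limit of the Lieb--Liniger model}, Discrete Contin. Dyn. Syst. 42 (2022).
\bibitem{Skl} E. Sklyanin, \emph{Method of the inverse scattering problem and the nonlinear quantum Schr\"odinger equation}, Sov. Phys. Dokl. 24 (1979).
\bibitem{Tao} T. Tao, \emph{Nonlinear Dispersive Equations}, CBMS 106, Amer. Math. Soc., 2006.
\bibitem{YMHO} V. Yurovsky, B. Malomed, R. Hulet, and M. Olshanii, \emph{Dissociation of one-dimensional matter-wave breathers due to quantum many-body effects}, Phys. Rev. Lett. 119 (2017).
\bibitem{ZS} V. Zakharov and A. Shabat, \emph{Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media}, Sov. Phys. JETP 34 (1972).
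\end{thebibliography}
\end{document}
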